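\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Mmb}{\overline{M}}
\newcommand{\Sg}{\mathbb{S}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Qb}{\mathbb{Q}}

\title{On the holomorphic forms on moduli spaces of stable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the moduli space $\Mmb_{g,n}$ of stable $n$-pointed curves of genus $g$ has no non-zero holomorphic $p$-forms for $0<p<2g-3$. More precisely, we bound from below the degree in which a given irreducible representation of the symmetric group $\Sg_n$ can occur among the holomorphic forms. In every positive genus there are representations for which the bound is attained. The main tool is a positivity property of the Chern classes $\lambda_1,\ldots,\lambda_{g-1}$ of the Hodge bundle, obtained by twisting with torsion line bundles.
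\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
Let $\Mmb_{g,n}$ be the moduli stack of complex stable curves of genus $g$ with $n$ marked points. Its cohomology is a representation of the symmetric group $\Sg_n$, and one would like to know which irreducible representations $V_\nu$ occur in which degrees. For the tautological classes, Faber and Pandharipande \cite{FP} bounded the length of $\nu$ and used the bound to detect non-tautological cohomology. Bergstr\"om and Minabe \cite{BM} showed that the bound is sharp in genus zero, by means of Hassett's spaces of weighted stable curves \cite{Hassett}. In this paper we study, in all genera, the classes which are furthest from being tautological, namely the holomorphic forms.

The spaces $H^{p,0}(\Mmb_{g,n})$ are birational invariants. They are known for $p\leq 18$, through the work in \cite{AC, BFP, CLP1, CLP2, Fontanari, CLPW}. For general $p$, Harer stability and the theorem of Madsen and Weiss show that they vanish if $0<p\leq (2g-2)/3$. Our first result extends this vanishing far outside the stable range, to about two thirds of the dimension of $\Mmb_g$.

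\begin{theorem}\label{thm:vanish}
For all $g$ and $n$ we have $H^{p,0}(\Mmb_{g,n})=0$ if $0<p<2g-3$.
\end{theorem}

Equivalently, $H^p(\Mmb_{g,n},\Oc)=0$ in this range. Our second result shows that the degree of a form also controls the shape of the representation it generates.

\begin{theorem}\label{thm:shape}
Suppose that $p>0$ and that $V_\nu$ occurs in $H^{p,0}(\Mmb_{g,n})$.
\begin{itemize}
\item[{\bf (i)}] If $\nu_2\geq1$, then $p\geq \max\,(2g-1,\ g+n-\nu_1)$.
\item[{\bf (ii)}] If $\nu_2\geq 2$, then $\nu_2\leq g$ and
$$p\ \geq\ 2g-3+\nu_2+(n-\nu_1).$$
\end{itemize}
\end{theorem}

The bound (i) is attained in genus one, and (ii) is attained with $\nu_2=g$ in every genus $g\geq2$, see Section~\ref{sec:examples}. Part (ii) can be seen as a counterpart for curves of Weissauer's vanishing theorem for vector-valued Siegel modular forms \cite{Weissauer}. We do not know whether the bound of Theorem~\ref{thm:vanish} is ever attained.

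The idea behind both theorems is the following. A form which is symmetric in $r$ of the points on which it essentially depends is annihilated by $\lambda_{g-r+1}$. Over curves of compact type, $\lambda_k$ is also the $k$th Chern class of the bundle with fiber $H^0(C,K\otimes L)$, for every torsion line bundle $L$. Each $L$ thus gives a semipositive form representing $\lambda_k$. These forms may be degenerate, but for $k\leq g-1$ they have no common null direction, see Theorem~\ref{thm:positive}. This proves (ii) for forms which vanish on the divisor of irreducible nodal curves. The general case follows by restricting to that divisor, and to do so we let marked points collide as in Hassett's spaces. For Theorem~\ref{thm:vanish} one case remains. There we extend the form to all higher genera and contradict the theorem of Madsen and Weiss.

Several ingredients are borrowed. Induction over the boundary by means of Harer's bound on the cohomological dimension is the method of Arbarello and Cornalba \cite{AC}. The action on holomorphic forms of identifying and forgetting points is studied in \cite{CLPW}. Keel and Sadun \cite{KS} used the passage from the vanishing of the class $\lambda_g$ to the pointwise vanishing of its Chern form. The Chern classes of the twisted Hodge bundles are a special case of those computed by Chiodo \cite{Chiodo}. To our knowledge, the simultaneous use of all the twists is new.

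Section~\ref{sec:prelim} sets up the calculus of forms with colliding points and lists the results we quote. The positivity theorem is proved in Section~\ref{sec:positive}. Section~\ref{sec:induction} contains the induction and the proof of Theorem~\ref{thm:vanish}. In Section~\ref{sec:length} we deduce Theorem~\ref{thm:shape} and give examples. The facts we need about Chern forms are in Appendix~\ref{sec:chern}.

%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:prelim}
We write $F^p_{g,n}:=H^0(\Mmb_{g,n},\Omega^p)=H^{p,0}(\Mmb_{g,n})$. Throughout we assume that $p>0$, so that $F^p_{0,n}=0$ and $F^p_{1,1}=0$.

\subsection{Weighted curves and colliding points}
Let $g\geq1$. Put $B:=M_g$ if $g\geq2$ and $B:=M_{1,1}$ if $g=1$, and let $\Cc^n\to B$ be the $n$-fold fiber product of the universal curve. The cotangent space of $B$ at a curve $C$ is $H^0(C,K^2)$. The Hodge bundle $\Eb$ has fiber $H^0(C,K)$, and $\lambda_k:=c_k(\Eb)$. Pullbacks along forgetful maps are omitted from the notation.

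Let $\Mmb_{g,\mathbf{a}}$ be Hassett's smooth and proper stack for the weight $\mathbf{a}=(1/n,\ldots,1/n)$. The reduction morphism $\Mmb_{g,n}\to\Mmb_{g,\mathbf{a}}$ is birational \cite[Theorems 2.1 and 4.1]{Hassett}, so the two stacks have the same holomorphic forms. On $\Mmb_{g,\mathbf{a}}$ the points may coincide freely. Hence $\xi\in F^p_{g,n}$ gives a closed holomorphic form $\xi(x_1,\ldots,x_n)$ on $\Cc^n$, which determines $\xi$.

Setting $x_i=x_j$ amounts to restricting $\xi$ to the divisor $\Mmb_{g,n-1}$ where these two points lie on a rational tail. Thus any substitution of variables in $\xi$ gives an element of some $F^p_{g,n'}$, and an identity between such substitutions holds on the whole compactified space.

\subsection{Additive forms}
For a holomorphic form $\xi$ on $\Cc^n$ and a new variable $x_i'$, put
$$\delta_i\xi:=\xi(\ldots,x_i,\ldots)-\xi(\ldots,x_i',\ldots).$$
Let $\iota_i\xi$ be the contraction of $\xi$ with the vertical tangent line of the $i$th factor. It is a form with values in the cotangent line at $x_i$. For $A\subset\{1,\ldots,n\}$, let $\delta_A$ and $\iota_A$ be the compositions of these operators over $i\in A$.

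\begin{lemma}\label{lem:delta}
Let $\xi$ be a holomorphic form on the part of $\Cc^n$ over an open subset of $B$. Then $\delta_A\xi=0$ if and only if $\iota_A\xi=0$.
\end{lemma}
\begin{proof}
Let $s$ be a holomorphic form with values in a line bundle pulled back along the map which forgets $x_i$. If $\iota_is=0$, then $s$ is a section of a vector bundle pulled back along this map. The fibers are compact and connected, so $s$ is itself a pullback. Hence $\iota_is=0$ and $\delta_is=0$ both mean that $s$ is a pullback. Since $\iota_i$ commutes with $\delta_j$ for $i\neq j$, we can exchange the operators one at a time.
\end{proof}

\begin{definition}
The \emph{depth} of a non-zero $\xi\in F^p_{g,n}$ is the largest cardinality of a set $A$ with $\delta_A\xi\neq0$.

A form is \emph{additive} in a pair of variables $(z,z')$ if $\xi(z,z'')=\xi(z,z')+\xi(z',z'')$, and we then write the pair as a single argument $z-z'$. For $\ell\geq 1$, let $P^p_{g,\ell}\subset F^p_{g,2\ell}$ be the space of forms
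$$\Phi(z_1-z_1',\ldots,z_\ell-z'_\ell)$$
which are additive in each of the $\ell$ pairs. The group $\Sg_\ell$ acts on it by permuting the arguments.
\end{definition}

If a form is additive in $(z,z')$, then $\delta_z$ reproduces it up to renaming a variable, and $\delta_z\delta_{z'}$ kills it. So a non-zero form which is additive in $\ell$ disjoint pairs has depth at least $\ell$, and the non-zero elements of $P^p_{g,\ell}$ have depth exactly $\ell$.

Conversely, let $\xi$ have depth $\ell\geq1$ and let $|A|=\ell$. Then $\delta_A\xi$ does not depend on the variables $x_i$ with $i\notin A$, and so
\begin{equation}\label{eq:top}
\delta_A\xi\in P^p_{g,\ell}.
\end{equation}
If $\xi$ has depth zero and $g\geq2$, then $\xi$ is pulled back from $F^p_{g,0}$, because $\Mmb_{g,n}\to\Mmb_g$ has local sections everywhere. In genus one there are no non-zero forms of depth zero, since $F^p_{1,1}=0$.

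For $\Phi\in P^p_{g,\ell}$, the form $\iota_{z_1}\cdots\iota_{z_\ell}\Phi$ is killed by every further vertical contraction. It is therefore a section
$$\varphi\in H^0(B,\Omega_B^{p-\ell}\otimes\Eb^{\otimes\ell}),$$
which we call the \emph{symbol} of $\Phi$. By Lemma~\ref{lem:delta}, it is non-zero if $\Phi$ is.

\subsection{Restriction to the boundary}
Let $\partial\colon F^p_{g,n}\to F^p_{g-1,n+2}$ be the pullback along the map which glues two new points $x$ and $y$. The form $\partial\xi$ is symmetric in $x$ and $y$, and $\partial$ commutes with substitutions in the old variables. If $g\geq 2$ and $z$ is one of the old variables, then
\begin{equation}\label{eq:node}
\partial\xi\,|_{z=x}=\partial\xi\,|_{z=y}.
\end{equation}
Indeed, both sides are the restriction of $\xi$ to the curves on which $x$ and $y$ are joined by a rational bridge carrying $z$.

We will use the following known facts.
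\begin{itemize}
\item[{\bf (F1)}] Let $D$ be a normal crossing divisor in a smooth proper Deligne--Mumford stack $X$. A class in $H^p(X)$ which pulls back to zero on the normalization of $D$ comes from $H^p_c(X\setminus D)$. See \cite{Deligne} and \cite[Section 2]{AC}.
\item[{\bf (F2)}] For a stable graph $\Gamma$, let $\Mmb_\Gamma$ be the product of the moduli spaces at its vertices and $E(\Gamma)$ its set of edges. The middle cohomology of the complex
$$H^p(\Mmb_g)\to\bigoplus_{|E(\Gamma)|=1}H^p(\Mmb_\Gamma)^{{\rm Aut}\,\Gamma}\to\bigoplus_{|E(\Gamma)|=2}H^p(\Mmb_\Gamma)$$
is ${\rm Gr}^W_pH^{p+1}_c(M_g)$. Here the second map is the difference of the pullbacks along the two edge contractions. See \cite{Deligne, GK}.
\item[{\bf (F3)}] For $g\geq2$ and every local system $\mathbb{V}$ of $\Qb$-vector spaces we have $H^i_c(M_g,\mathbb{V})=0$ if $i<2g-1$, see \cite{Harer86}. Moreover $H^{2g-1}_c(M_g,\Qb)=0$, see \cite{CFP, MSS}.
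\item[{\bf (F4)}] For fixed $p$ and large $g$ we have $F^p_{g,0}=0$. Indeed, holomorphic forms inject into $H^p(M_g)$ by \cite{Deligne}, and for large $g$ this group is spanned by monomials in the algebraic classes $\kappa_i$ by \cite{Harer85, MW}.
\end{itemize}

%%%%%%%%%%%%%%%%%%%%%%
\section{The positivity theorem}\label{sec:positive}
\subsection{Products of twisted differentials}
Let $C$ be a smooth curve and $L\in{\rm Pic}^0(C)$. We denote by $N_k(L)\subset\bigwedge^kH^0(C,K^2)$ the span of the elements
$$\omega\omega_1\wedge\cdots\wedge\omega\omega_k,\qquad \omega\in H^0(K\otimes L^{-1}),\quad \omega_1,\ldots,\omega_k\in H^0(K\otimes L).$$
We regard them as $k$-forms on $B$ at the point $C$.

\begin{lemma}\label{lem:span}
If $1\leq k\leq g-1$, then $\bigwedge^kH^0(K^2)$ is the sum of the subspaces $N_k(L)$, where $L$ runs over the non-trivial torsion line bundles.
\end{lemma}
\begin{proof}
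Let $f$ be a linear functional which vanishes on all these subspaces. For $L\neq\Oc$ the spaces $H^0(K\otimes L^{\pm1})$ have constant dimension $g-1$. Hence the vanishing of $f$ on $N_k(L)$ is a closed condition on ${\rm Pic}^0(C)\setminus\{\Oc\}$. Torsion points are dense, so $f$ vanishes on $N_k(L)$ for all $L\neq\Oc$.

Choose general points $q_1,\ldots,q_{3g-3}\in C$. Evaluation at these points gives a basis of $H^0(K^2)^\vee$, and no $2g-2$ of them form a canonical divisor. Let $s_1,\ldots,s_{3g-3}$ be the dual basis. Any $k$ of the $s_i$ vanish simultaneously at $3g-3-k\geq2g-2$ of the points. Let $D$ be the sum of $2g-2$ of these common zeros and put $L=K(-D)\neq\Oc$. Then $K\otimes L^{-1}=\Oc(D)$ and $K\otimes L=K^2(-D)$, so the wedge product of the $k$ sections lies in $N_k(L)$. These wedge products form a basis, and therefore $f=0$.
\end{proof}

\subsection{Symmetric forms}
The subspace $N_k(\Oc)$ enters through the fact that holomorphic forms are closed.

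\begin{lemma}\label{lem:higgs}
Let $\Phi\in P^p_{g,\ell}$ be non-zero and symmetric in its first $r\geq1$ arguments. Then $r\leq g$ and $p\geq\ell+r$. Moreover $\Phi\wedge N_{g-r+1}(\Oc)=0$ at every point of $\Cc^{2\ell}$.
\end{lemma}
\begin{proof}
Since contractions anticommute, the symbol $\varphi$ is alternating in the first $r$ factors of $\Eb^{\otimes\ell}$. Hence $r\leq g$.

Let $\mathcal{H}\supset\Eb$ be the flat bundle with fiber $H^1(C,\mathbb{C})$. Locally on $B$, fix sections $z'_j$ and integrate $\Phi$ over the points $z_j$ moving in continuous families of $1$-cycles $\gamma_j$. The result is a closed form, and up to sign it is the pairing of $\varphi$ with $\gamma_1\otimes\cdots\otimes\gamma_\ell$. Thus $\nabla\varphi=0$ in $\Omega^{p-\ell+1}_B\otimes\mathcal{H}^{\otimes\ell}$.

We project this equation to $\mathcal{H}/\Eb=\Eb^\vee$ in the first factor. Fix a curve $C$, put $E=H^0(K)$ and $Q=H^0(K^2)$, and let $e_1,\ldots,e_g$ be a basis of $E$. The map $E\to Q\otimes E^\vee$ induced by $\nabla$ is given, up to a constant, by multiplication of differentials. So for every $\omega\in E$, the element $\varphi\in\bigwedge^{p-\ell}Q\otimes\bigwedge^rE\otimes E^{\otimes(\ell-r)}$ is killed by
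$$\theta_\omega:=\sum_{a=1}^g(\omega e_a\wedge\,\cdot\,)\otimes (e_a^\vee\lrcorner\,\cdot\,)\otimes{\rm id}.$$

Let $\omega\neq0$ and write $Q=\omega E\oplus Q'$. Identifying $\omega E$ with $E$, the operator $\theta_\omega$ becomes a direct sum of copies of the maps
$$\textstyle\bigwedge^sE\otimes\bigwedge^rE\longrightarrow\bigwedge^{s+1}E\otimes\bigwedge^{r-1}E.$$
Up to sign, this is the raising operator of $\mathfrak{sl}_2$ on the weight $s-r$ part of $\bigwedge(E\otimes\mathbb{C}^2)$. It is therefore injective for $s<r$. Hence every term of $\varphi$ contains at least $r$ factors from $\omega E$. This gives $p-\ell\geq r$ and $\varphi\wedge\bigwedge^{g-r+1}(\omega E)=0$.

Finally, let $\beta=\omega\omega_1\wedge\cdots\wedge\omega\omega_{g-r+1}$ for local holomorphic sections $\omega,\omega_i$ of $\Eb$. The form $\Phi\wedge\beta$ is additive in all $\ell$ pairs and is killed by $\iota_{z_1}\cdots\iota_{z_\ell}$. It vanishes by Lemma~\ref{lem:delta}.
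\end{proof}

\subsection{The twisted Hodge bundles}\label{sec:twisted}
Let $g\geq2$ and $m\geq1$. Consider the proper stack of connected admissible $\mu_m$-covers $\widetilde C\to C$ of stable $n$-pointed curves of genus $g$ which are unramified over the smooth locus of $C$, see \cite{ACV}. Every smooth pointed curve with a line bundle of order $m$ defines a point of it.

Take a component of this stack and a generically finite surjection onto it from a smooth projective variety $Y$, chosen as in Proposition~\ref{prop:good}. Let $Y^{\circ}\subset Y^{\rm ct}\subset Y$ be the open sets where $C$ is smooth and of compact type, respectively. The loop around a separating node is null-homologous in a nearby smooth curve. Hence the cover is \'etale over $Y^{\rm ct}$, where it is given by a line bundle $L$ on the total space of the family $\pi\colon C\to Y^{\rm ct}$ with $L^m\cong\Oc$.

The Hodge bundle of $\widetilde C$ splits on $Y$ into eigenbundles for $\mu_m$. Let $\Eb_L$ be the one which equals $\pi_*(\omega_\pi\otimes L)$ on $Y^{\rm ct}$. For $m=1$ it is $\Eb$.

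\begin{lemma}\label{lem:grr}
We have $c_k(\Eb_L)=\lambda_k$ in $H^{2k}(Y^{\rm ct},\Qb)$.
\end{lemma}
\begin{proof}
Let $m\geq2$. Since $\widetilde C$ is connected, $L^{-1}$ has no sections on any fiber. So $R^1\pi_*(\omega_\pi\otimes L)=0$, while $R^1\pi_*\omega_\pi=\Oc$. As $L$ is torsion we have ${\rm ch}(L)=1$, and Grothendieck--Riemann--Roch gives ${\rm ch}(\Eb_L)={\rm ch}(\Eb)-1$.
\end{proof}

\subsection{The main theorem}
\begin{theorem}\label{thm:positive}
Let $1\leq k\leq g-1$ and let $\xi\in F^p_{g,n}$ satisfy $\partial\xi=0$. If $\lambda_k\cdot\xi=0$ in $H^*(\Mmb_{g,n})$, then $\xi\wedge\beta=0$ for every local holomorphic $k$-form $\beta$ on $M_g$.
\end{theorem}
\begin{proof}
Put $e=3g-3+n-p-k$. If $e<0$ there is nothing to prove. Otherwise take any $Y$ as in Section~\ref{sec:twisted}, with a K\"ahler form $\eta$. By (F1), the class of $\bar\xi$ comes from $H^p_c(Y^{\rm ct})$. Lemma~\ref{lem:grr} then gives
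$$\int_Yc_k(\Eb_L)\,\xi\,\bar\xi\,\eta^e=\int_Y\lambda_k\,\xi\,\bar\xi\,\eta^e=0.$$
By Proposition~\ref{prop:good}, the left hand side can be computed on $Y^\circ$ with the Chern form of the Hodge metric. By Lemma~\ref{lem:chern}, the integrand is then a non-zero constant times
$$\sum_j|\psi_j\wedge\xi|^2\ \eta^{\dim Y},$$
where at each point the $\psi_j$ span the pullback of $N_k(L)$. It follows that $\xi\wedge N_k(L)=0$ on the dense open set where $Y\to\Mmb_{g,n}$ is \'etale and $C$ is smooth.

We now let $m$ and the component vary. By continuity, $\xi\wedge N_k(L)=0$ for every smooth pointed curve and every non-trivial torsion line bundle $L$ on it. We conclude by Lemma~\ref{lem:span}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%
\section{The induction}\label{sec:induction}
\subsection{Base cases}
The base cases are the forms killed by $\partial$.

\begin{proposition}\label{prop:base}
Let $\Phi\in P^p_{g,\ell}$ be non-zero and symmetric in $r\geq2$ of its arguments. If $\partial\Phi=0$, then $p\geq2g-3+\ell+r$.
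\end{proposition}
\begin{proof}
Put $k=g-r+1$. Then $1\leq k\leq g-1$ by Lemma~\ref{lem:higgs}. The same lemma and Lemma~\ref{lem:chern} show that the product of $\Phi$ with the $k$th Chern form of $\Eb$ vanishes pointwise. Hence $\lambda_k\cdot\Phi=0$, by Proposition~\ref{prop:good} with $m=1$. Theorem~\ref{thm:positive} now shows that the symbol satisfies $\varphi\wedge\beta=0$ for every $k$-form $\beta$. Since $\varphi$ is a non-zero vector-valued form of degree $p-\ell$ on $M_g$, this forces $p-\ell+k>3g-3$.
\end{proof}

\begin{lemma}\label{lem:ct}
Let $\xi\in F^p_{g,n}$ be non-zero of depth $\ell$. If $\partial\xi=0$, then $p\geq\max(2g,\,g+\ell)$.
\end{lemma}
\begin{proof}
We use induction on $g$. By \eqref{eq:top} we may assume that $\xi\in P^p_{g,\ell}$ if $\ell\geq1$, and we may assume that $n=0$ if $\ell=0$. If $g=1$, then $\ell\geq1$, and $p\geq\ell+1$ by Lemma~\ref{lem:higgs}. Let $g\geq2$.

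Suppose first that $\xi$ vanishes on all divisors of curves with two components of positive genus. By (F1), applied to $\Mmb_{g,\mathbf a}$ (or to $\Mmb_g$ if $\ell=0$), it comes from $H^p_c(\Cc^{2\ell})$. If $\ell=0$, then $p\geq2g$ by (F3). If $\ell\geq1$, we can choose the lift to be anti-invariant under each exchange $z_j\leftrightarrow z'_j$. The corresponding part of $H^*(C^{2\ell})$ lies in degrees at least $\ell$. The Leray spectral sequence and (F3) give $p\geq2g-1+\ell$, which suffices.

Otherwise $\xi$ has non-zero pullback to a product $\Mmb_{g_1,n_1+1}\times\Mmb_{g_2,n_2+1}$ with $g_1,g_2\geq1$. We may assume that no pair $(z_j,z_j')$ is split between the factors. Indeed, for a split pair we place a new point $w$ on a rational bridge at the node and write
$$\xi(z_j-z_j')=\xi(z_j-w)+\xi(w-z_j').$$
Each term on the right is a substitution in a pullback for which this pair is not split, and one of them is non-zero.

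So $n_i=2\ell_i$ with $\ell_1+\ell_2=\ell$. Take a non-zero K\"unneth component, of bidegree $(p_1,p_2)$. A component of bidegree $(p,0)$ can be computed by fixing any point of the second factor, for instance a curve with a non-separating node. It therefore vanishes, and by symmetry $p_1,p_2>0$. Our component lies in $W_1\otimes W_2$, where $W_i\subset F^{p_i}_{g_i,2\ell_i+1}$ consists of the forms which are killed by $\partial$ and are additive in the $\ell_i$ pairs. By induction $p_i\geq\max(2g_i,\,g_i+\ell_i)$, and we add the two inequalities.
\end{proof}

\subsection{Lowering the genus}
The relation \eqref{eq:node} shows that what is lost in genus under $\partial$ is regained in depth or in symmetry.

\begin{lemma}\label{lem:lower}
Let $g\geq2$ and let $\Phi\in P^p_{g,\ell}$ satisfy $\partial\Phi\neq0$. Then there is a non-zero form $\Psi$ of one of the following kinds.
\begin{itemize}
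\item[(a)] $\Psi\in P^p_{g-1,\ell+2}$ is symmetric in its last two arguments, and has all the symmetries of $\Phi$ in the first $\ell$.
\item[(b)] $\Psi\in P^p_{g-1,\ell+1}$ is symmetric in all its arguments.
\end{itemize}
\end{lemma}
\begin{proof}
If $\delta_x\delta_y\partial\Phi\neq0$, then this form is of kind (a). Suppose that it vanishes. Suppressing the old arguments, we then have
$$\partial\Phi(x,y)-\partial\Phi(x',y)-\partial\Phi(x,y')+\partial\Phi(x',y')=0.$$
Setting $x'=y$ and $y'=x$ gives $\partial\Phi(x,y)=\sigma(x)+\sigma(y)$, where $\sigma(x):=\frac12\partial\Phi(x,x)$. Put $\Psi:=\delta_x\sigma\in P^p_{g-1,\ell+1}$.

Fix $j\leq\ell$ and display the $j$th argument by writing $\sigma(z_j-z_j';x)$. By \eqref{eq:node} and additivity, $\partial\Phi$ vanishes when its $j$th argument is $x-y$. That is,
\begin{equation}\label{eq:sigma}
\sigma(x-y;x)+\sigma(x-y;y)=0.
\end{equation}
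Applying $\delta_x\delta_y$ to \eqref{eq:sigma} we obtain
$$-\Psi(y-y';x-x')+\Psi(x-x';y-y')=0.$$
So $\Psi$ is invariant under exchanging its last argument with any other, and hence it is symmetric. If $\Psi$ were zero, then $\sigma$ would be independent of its last variable, and \eqref{eq:sigma} would give $\sigma=0$. This contradicts $\partial\Phi\neq0$.
\end{proof}

\begin{theorem}\label{thm:additive}
Let $\Phi\in P^p_{g,\ell}$ be non-zero.
\begin{itemize}
\item[{\bf (i)}] We have $p\geq\max(2g-1,\,g+\ell)$.
\item[{\bf (ii)}] If $\Phi$ is symmetric in $r\geq2$ arguments, then $r\leq g$ and $p\geq2g-3+\ell+r$.
\end{itemize}
\end{theorem}
\begin{proof}
We first prove (ii), by induction on $g$. We have $g\geq r\geq2$ by Lemma~\ref{lem:higgs}. If $\partial\Phi=0$, we are done by Proposition~\ref{prop:base}. Otherwise we apply the induction hypothesis to the form $\Psi$ of Lemma~\ref{lem:lower}. In case (a) we get
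$$p\geq2(g-1)-3+(\ell+2)+r=2g-3+\ell+r.$$
In case (b) we get
$$p\geq2(g-1)-3+2(\ell+1)=2g-3+2\ell\geq2g-3+\ell+r.$$

For (i), the case $\partial\Phi=0$ follows from Lemma~\ref{lem:ct}, and it includes $g=1$. Otherwise $g\geq2$ and we apply (ii) to $\Psi$. This gives $p\geq2g-1+\ell$ in case (a) and $p\geq2g-3+2\ell$ in case (b). In both cases $p\geq2g-2+\ell$, which implies (i).
\end{proof}

\subsection{Forms without marked points}
\begin{proof}[Proof of Theorem~\ref{thm:vanish}]
Let $g$ be the smallest genus for which the theorem fails, and let $\xi$ be a non-zero form of degree $0<p<2g-3$. By \eqref{eq:top} and Theorem~\ref{thm:additive}(i), there are no $p$-forms of positive depth in genus $g$ or $g-1$. In particular we may assume that $n=0$.

\emph{Step 1. There are forms $\tau_h\in F^p_{h,0}$ for $2\leq h\leq g$ such that $\tau_g=\xi$ and $\partial\tau_h=\tau_{h-1}$, where we put $\tau_1=\tau_0=0$.}

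The form $\partial\tau_g$ is independent of its two variables. Suppose that the same holds for $\partial\tau_h$. If $h=2$, then $\partial\tau_h=0$. If $h\geq3$, then $\partial\tau_h$ is the pullback of a form $\tau_{h-1}$. The form $\partial\partial\tau_h$ is independent of the first pair of glued points and is invariant under exchanging the two pairs. So it is also independent of the second pair. Hence $\partial\tau_{h-1}$ is independent of its variables, and we can continue.

\emph{Step 2. For $a,b\geq1$ with $a+b\leq g$, the pullback of $\tau_{a+b}$ to $\Mmb_{a,1}\times\Mmb_{b,1}$ is $\tau_a+\tau_b$.}

The component of bidegree $(p,0)$ can be computed by fixing a rational curve with $b$ nodes in the second factor. It is then a substitution in $\partial^b\tau_{a+b}=\tau_a$, so it equals $\tau_a$. In the same way, the component of bidegree $(0,p)$ is $\tau_b$.

Fix $p_1,p_2>0$ with sum $p$, and let $\rho_{a,b}$ be the component of bidegree $(p_1,p_2)$. By Step 1,
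$$(\partial\otimes1)\rho_{a,b}=\rho_{a-1,b},\qquad(1\otimes\partial)\rho_{a,b}=\rho_{a,b-1},$$
where $\rho_{0,b}=\rho_{a,0}=0$. Suppose that some $\rho_{a,b}$ is non-zero, and choose one with $b$ minimal. The second equation shows that $F^{p_2}_{b,1}$ contains a non-zero form killed by $\partial$. So $p_2\geq2b$ by Lemma~\ref{lem:ct}. The first equation shows that $\rho_{g-b,b}\neq0$. Hence $F^{p_1}_{g-b,1}\neq0$ with $0<p_1<2(g-b)-3$, which contradicts the choice of $g$.

\emph{Step 3. Extension to higher genus.}

By Steps 1 and 2, for $2\leq h\leq g$ and every stable graph $\Gamma$ of genus $h$,
\begin{equation}\label{eq:sum}
\tau_h|_{\Mmb_\Gamma}=\sum_{v}\tau_{g(v)},
\end{equation}
where $g(v)$ is the genus of the vertex $v$. Let $G>g$, and suppose that forms $\tau_h$ satisfying \eqref{eq:sum} have been found for all $h<G$. For each graph $\Gamma$ of genus $G$ with one edge, the right hand side of \eqref{eq:sum} is defined and is invariant under ${\rm Aut}\,\Gamma$. On a graph with two edges, both pullbacks of these forms equal $\sum_v\tau_{g(v)}$. They therefore define a cocycle in the complex of (F2).

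Since $p+1<2G-1$, this cocycle comes from a class in $H^p(\Mmb_G)$ by (F3). Let $\tau_G$ be the part of type $(p,0)$ of this class. It satisfies \eqref{eq:sum} for graphs with one edge, and hence for all graphs.

We obtain forms $\tau_G\in F^p_{G,0}$ for all $G>g$. They are non-zero because $\partial^{G-g}\tau_G=\xi$. This contradicts (F4).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%
\section{Shapes and lengths}\label{sec:length}
\subsection{From additive forms to partitions}
\begin{proof}[Proof of Theorem~\ref{thm:shape}]
Filter $F^p_{g,n}$ by depth. The forms of depth zero are $\Sg_n$-invariant. For $\ell\geq1$, by \eqref{eq:top}, the map $\xi\mapsto(\delta_A\xi)_{|A|=\ell}$ embeds the $\ell$th graded piece into
$${\rm Ind}_{\Sg_\ell\times\Sg_{n-\ell}}^{\Sg_n}\bigl(P^p_{g,\ell}\boxtimes V_{(n-\ell)}\bigr).$$
Suppose that $V_\nu$ occurs in $F^p_{g,n}$ and that $\nu_2\geq1$. By Pieri's rule there are $\ell\geq1$ and $V_\mu\subset P^p_{g,\ell}$ with $\nu_1\geq\mu_1\geq\nu_2\geq\mu_2\geq\cdots$. In particular $\mu_1\geq\nu_2$ and $\ell\geq n-\nu_1$. The representation $V_\mu$ contains a non-zero vector fixed by $\Sg_{\mu_1}$. We apply Theorem~\ref{thm:additive} to this vector, with $r=\mu_1$.
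\end{proof}

The length $l(V)$ of a representation $V$ is the largest number of parts of a partition $\nu$ with $V_\nu\subset V$.

\begin{corollary}\label{cor:length}
If $p>0$ and $H^{p,0}(\Mmb_{g,n})\neq0$, then $l\bigl(H^{p,0}(\Mmb_{g,n})\bigr)\leq p-g+1$.
\end{corollary}
\begin{proof}
A partition $\nu$ has at most $n-\nu_1+1$ parts, so for $\nu\neq(n)$ this follows from Theorem~\ref{thm:shape}(i). For $\nu=(n)$ we need $p\geq g$. For forms of positive depth this is Theorem~\ref{thm:additive}(i). A form of depth zero has $g\geq3$, since $\Mmb_2$ is rational, and then $p\geq2g-3\geq g$.
\end{proof}

\subsection{Examples}\label{sec:examples}
In genus one, a cusp form of weight $p+1$ for ${\rm SL}_2(\mathbb{Z})$ contributes $V_{(n-p+1,1^{p-1})}$ to $H^{p,0}(\Mmb_{1,n})$ for all $n\geq p$, see \cite[Proposition 2.2]{CLP2}. This gives equality in Theorem~\ref{thm:shape}(i) and in Corollary~\ref{cor:length}.

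Now let $g\geq2$. Pushing forward along the forgetful maps gives
$$H^0\bigl(\Mmb_{g,\ell},K_{\Mmb_{g,\ell}}\bigr)=H^0\bigl(\Mmb_g,K_{\Mmb_g}\otimes\Eb^{\otimes\ell}\bigr),$$
where the action of $\Sg_\ell$ on the right is twisted by the sign. The line bundle $\det\Eb$ is big, so $K_{\Mmb_g}\otimes(\det\Eb)^{a}$ has a non-zero section for all large $a$. By Schur--Weyl duality, $V_{(g^a)}$ then occurs among the forms of top degree $p=3g-3+ag$ on $\Mmb_{g,ag}$.

The pullbacks of these forms along the various maps $\Mmb_{g,n}\to\Mmb_{g,ag}$ are independent, as one sees by applying the operators $\iota_A$. They therefore span the induced representation. For $n\geq(a+1)g$ it contains $V_\nu$ with $\nu=(n-ag,g^a)$, and
$$p=2g-3+\nu_2+(n-\nu_1).$$
So both inequalities of Theorem~\ref{thm:shape}(ii) are attained in every genus $g\geq2$.

\appendix
%%%%%%%%%%%%%%%%%%%%%%
\section{Chern forms of Hodge bundles}\label{sec:chern}
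We keep the notation of Section~\ref{sec:twisted}. Over $Y^\circ$ the bundle $\Eb_L$ carries the Hodge metric. The following computation is classical, see \cite{BC}.

\begin{lemma}\label{lem:chern}
At each point of $Y^\circ$, the $k$th Chern form of $\Eb_L$ equals $i^{k^2}\sum_j\psi_j\wedge\bar\psi_j$, where the $(k,0)$-forms $\psi_j$ span the pullback of $N_k(L)$.
\end{lemma}
\begin{proof}
Choose orthonormal bases $(e_a)$ of $H^0(K\otimes L)$ and $(e'_c)$ of $H^0(K\otimes L^{-1})$. The derivative of the period map of $\widetilde C$ pairs these two eigenspaces by multiplication. By Griffiths' formula \cite{Griffiths}, the curvature matrix of $\Eb_L$ is, up to transposition,
$$\Theta_{ab}=\sum_cT_{ac}\wedge\overline{T}_{bc},$$
where $T_{ac}$ is a fixed non-zero multiple of the $1$-form $e_ae'_c\in H^0(K^2)$. For $I=\{a_1<\cdots<a_k\}$ and $\mathbf{c}=(c_1,\ldots,c_k)$ put
$$\psi_{I,\mathbf c}:=\sum_{w\in\Sg_k}T_{a_1c_{w(1)}}\wedge\cdots\wedge T_{a_kc_{w(k)}}.$$
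In the expansion of a principal minor of $\Theta$, the sign of a permutation cancels against the sign from reordering the $1$-forms $\overline{T}_{bc}$. Hence
$$\det(\Theta_{ab})_{a,b\in I}=(-1)^{\binom k2}\sum_{\mathbf c}T_{a_1c_1}\wedge\cdots\wedge T_{a_kc_k}\wedge\bar\psi_{I,\mathbf c}
=\frac{(-1)^{\binom k2}}{k!}\sum_{\mathbf c}\psi_{I,\mathbf c}\wedge\bar\psi_{I,\mathbf c}.$$
The Chern form is $(i/2\pi)^k$ times the sum of these minors. Up to non-zero factors, the $\psi_{I,\mathbf c}$ are the coefficients of the polynomial map $\omega\mapsto\omega e_{a_1}\wedge\cdots\wedge\omega e_{a_k}$. They therefore span $N_k(L)$, and it remains to rescale them.
\end{proof}

\begin{proposition}\label{prop:good}
The variety $Y$ can be chosen so that the Chern forms of $\Eb_L$ are integrable and, as currents on $Y$, represent the Chern classes of $\Eb_L$.
\end{proposition}
\begin{proof}
After a further cover and blow-up, $Y\setminus Y^\circ$ is a normal crossing divisor, and the period map of $\widetilde C$ extends to a morphism from $Y$ to a smooth toroidal compactification of a Siegel modular variety of neat level. The Hodge metric on the Hodge bundle of $\widetilde C$ is then good in the sense of Mumford \cite[Theorem 3.1]{Mumford}. Goodness consists of growth conditions on the matrix of the metric, on the inverse of its determinant and on the connection matrix. It passes to orthogonal holomorphic direct summands, and so to $\Eb_L$. The Chern forms of a good metric have the stated properties by \cite[Theorem 1.4]{Mumford}.
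\end{proof}

\end{document}
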